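# Complex interpolation and the error exponents of composite quantum hypothesis testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Chernoff, Hoeffding, Stein and strong converse exponents for testing one arbitrary compact set of finite-dimensional quantum states against another, given i.i.d. copies. The formulas are variational and involve no regularization over the number of copies. They use the matrix means obtained by complex interpolation of Hilbert norms over the circle, considered by Bourin and Ricard. We also solve, for every compact set of positive matrices, the tensor power domination problem of Frenkel, Mosonyi, Vrana and Weiner.

## 1. Introduction

### 1.1. The problem and previous results

A *family* is a nonempty compact set of positive semidefinite matrices of one size. It is *definite* if all its members are invertible. For families $\mathcal R,\mathcal S\subset M_d$, $d\ge2$, and a test $0\le T\le I$ on $(\mathbb C^d)^{\otimes n}$, put
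$$\alpha_n(T)=\max_{\rho\in\mathcal R}\operatorname{Tr}\rho^{\otimes n}(I-T),\qquad \beta_n(T)=\max_{\sigma\in\mathcal S}\operatorname{Tr}\sigma^{\otimes n}T,$$
$$p_n(\mathcal R,\mathcal S)=\min_T\max\{\alpha_n(T),\beta_n(T)\}.$$
Write $\operatorname{rate}x_n=\liminf_n(-\frac1n\log x_n)$. For families of states, the Chernoff, direct (Hoeffding), Stein and strong converse exponents are
$$\begin{aligned}
E_{\rm Ch}&=\operatorname{rate}p_n,\\
E_{\rm dir}(s)&=\sup\{\operatorname{rate}\alpha_n(T_n):\operatorname{rate}\beta_n(T_n)>s\},\\
E_{\rm St}&=\sup\{\operatorname{rate}\beta_n(T_n):\alpha_n(T_n)\to0\},\\
E_{\rm sc}(s)&=\inf\{\operatorname{rate}(1-\alpha_n(T_n)):\operatorname{rate}\beta_n(T_n)>s\}.
\end{aligned}$$

For two single states, all four are given by one-copy divergences. This is work of Hiai–Petz, Ogawa–Nagaoka, Audenaert et al., Nussbaum–Szkoła, Hayashi, Nagaoka and Mosonyi–Ogawa; see [ANSV, MO]. For composite hypotheses the following was known.

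* Berta, Brandão and Hirche [BBH] expressed $E_{\rm St}$ as a regularized relative entropy; see also Lami [La]. Fang and Hayashi [FH] obtained regularized Hoeffding formulas for hypotheses closed under tensor products.
* Mosonyi, Szilágyi and Weiner [MSW] showed that the exponents can differ from the worst pairwise ones even when $|\mathcal R|=1$ and $|\mathcal S|=2$. They proved equality for the first three exponents in special cases, such as finite sets of pure states.
* Bunth and Vrana [BV] determined $E_{\rm sc}$ when $\mathcal S$ is commutative and definite.
* There are one-copy achievability bounds in terms of reverse sandwiched divergences; see [FVK] and its references.

The best general one-copy converse bounds are those of Frenkel, Mosonyi, Vrana and Weiner [FMVW]. Let
$$\mathcal C(\mathcal A)=\Big\{C\ge0:\ \operatorname{Tr}C^{\otimes n}T\le\max_{A\in\mathcal A}\operatorname{Tr}A^{\otimes n}T\ \text{ for all }n\text{ and all }T\ge0\Big\}.$$
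Their bounds are
$$E_{\rm dir}(s)\le\inf_{C'\in\mathcal C(\mathcal R),\,C\in\mathcal C(\mathcal S)}H_s(C'\|C),\qquad E_{\rm sc}(s)\ge\sup_{\rho\in\mathcal R,\,C\in\mathcal C(\mathcal S)}H_s^*(\rho\|C).\tag{1}$$
Here $H_s=\sup_{0<\alpha<1}\frac{\alpha-1}{\alpha}(s-D_\alpha)$ and $H^*_s=\sup_{\alpha>1}\frac{\alpha-1}{\alpha}(s-D^*_\alpha)$, where $D_\alpha$ and $D_\alpha^*$ are the Petz and sandwiched Rényi divergences.

They pose the problem of constructing a subset of $\mathcal C(\mathcal A)$ that contains all its maximal elements, and solve it when $\mathcal A$ is commutative or has two elements. They also point out that only regularized expressions are known for the exponents in general.

### 1.2. Interpolation means

Following Donoghue, Bourin and Ricard [BR, §3.1] identify the weighted geometric mean $A\#_tB$ with complex interpolation of two Hilbert norms. They remark that interpolation over the circle [CCRSW] gives a mean of several matrices, with the drawback that it depends on how the matrices are arranged on the circle. We use all the arrangements together.

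Let $W$ be a positive definite *step function* on the unit circle $\mathbb T$, that is, one that is constant on each arc of a finite partition. By the Wiener–Masani theorem [WM], $W=\Phi\Phi^*$ a.e., where $\Phi$ and $\Phi^{-1}$ are bounded and holomorphic in the disc. Define the *interpolation mean*
$$G(W)=\Phi(0)\Phi(0)^*.$$
Up to the orientation of $\mathbb T$, this is the mean of [BR].

If $W=B$ on a set of normalized measure $t$ and $W=A$ elsewhere, then $G(W)=A\#_tB$. Indeed, take $\Phi=A^{1/2}(A^{-1/2}BA^{-1/2})^{g/2}$, where $g$ is holomorphic and $\operatorname{Re}g$ is the harmonic measure of that set.

For a family $\mathcal A$, let $\mathfrak M(\mathcal A)$ be the set of all limits of sequences $G(W_j+\varepsilon_jI)$, where the $W_j$ are $\mathcal A$-valued step functions and $\varepsilon_j\downarrow0$. For definite $\mathcal A$ this is simply the closure of the set of interpolation means. Put
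$$\mathfrak I(\mathcal A)=\{C:\ 0\le C\le M\text{ for some }M\in\mathfrak M(\mathcal A)\}.$$
Both sets are compact and contain $\mathcal A$.

### 1.3. Results

Let $V$ be $M_d$ with the Hilbert–Schmidt inner product. The maps $L_\rho Z=\rho Z$ and $R_\sigma Z=Z\sigma$ are positive operators on $V$. Set
$$\mathcal L=\{L_\rho:\rho\in\mathcal R\}\cup\{R_\sigma:\sigma\in\mathcal S\},\qquad \tau(M)=\langle I,M(I)\rangle.$$
Define the mountain pass value
$$\boxed{\,Q(\mathcal R,\mathcal S)=\sup_\Gamma\ \inf_{M\in\Gamma}\tau(M)\,}$$
where $\Gamma$ runs over the connected subsets of $\mathfrak I(\mathcal L)$ that contain some $L_\rho$ and some $R_\sigma$.

For two invertible states, the interpolation means form the arc $L_\rho^{1-t}R_\sigma^t$. On this arc $\tau$ is the familiar quantity $\operatorname{Tr}\rho^{1-t}\sigma^t$.

**Theorem 1.** For any two families, $\limsup_n p_n^{1/n}=Q$. If both are definite, then for all $n\ge1$,
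$$c^{-1}n^{-4d^2}Q^n\le p_n\le c\,n^{4d^2}Q^n.\tag{2}$$
The constant $c$ depends only on $d$ and on the ratio $\kappa$ of the largest to the smallest eigenvalue occurring in $\mathcal R\cup\mathcal S$.

**Theorem 2.** Let $\mathcal R,\mathcal S$ be any two families of states, and let $\mathcal D$ be the set of all states on $\mathbb C^d$. Then
$$\begin{aligned}
E_{\rm Ch}&=-\log Q(\mathcal R,\mathcal S),\\
E_{\rm dir}(s)&=\sup\{r:Q(e^r\mathcal R,e^s\mathcal S)<1\},\\
E_{\rm St}&=\sup\{s:Q(\mathcal R,e^s\mathcal S)<1\},\\
E_{\rm sc}(s)&=\max\{r:e^r\rho\in\mathfrak I(\mathcal D\cup e^s\mathcal S)\text{ for some }\rho\in\mathcal R\}.
\end{aligned}$$

**Theorem 3.** For every family, $\mathcal C(\mathcal A)=\mathfrak I(\mathcal A)$. In particular, $\mathfrak M(\mathcal A)$ lies in $\mathcal C(\mathcal A)$ and contains all its maximal elements.

Theorem 3 solves the construction problem of [FMVW]. The next result shows that Theorem 2 strictly improves on (1), already for a qubit with two alternatives.

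**Theorem 4.** Let $\mathcal S=\{\sigma_0,\sigma_1\}$ consist of two noncommuting real $2\times2$ states with the same determinant $\Delta>0$. Let $\mathcal R=\{\psi\psi^*\}$, where $\psi=(1,i)^{\mathsf T}/\sqrt2$, and put $s_0=-\frac12\log\Delta$. Then
$$E_{\rm St}<s_0=\min_{C\in\mathcal C(\mathcal S)}D(\psi\psi^*\|C),$$
where $D$ is the relative entropy. Both inequalities in (1) are strict for all $s<s_0$ sufficiently close to $s_0$.

The formulas involve only matrices of size $d$ or $d^2$. They are not closed forms, since the number of arcs is unrestricted. For definite families, (2) shows that $\lim p_n^{1/n}$ exists and that $-\frac1n\log p_n$ approximates $-\log Q$ within $O(\log n/n)$. For singular families we determine the exponents as defined above, but do not assert that this limit exists.

## 2. Interpolation means and polynomial hulls

For a compact set $K\subset\mathbb C^m$, write $\|P\|_K=\max_K|P|$. Its polynomial hull is
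$$\widehat K=\{z:|P(z)|\le\|P\|_K\text{ for all polynomials }P\}.$$
Integrals over $\mathbb T$, spheres and unitary groups are normalized. We use three classical theorems.

* **(P)** (Poletsky [P].) If $u:\mathbb C^m\to[-\infty,\infty)$ is upper semicontinuous, then $v(a)=\inf_f\int_{\mathbb T}u\circ f$ is plurisubharmonic or identically $-\infty$. The infimum is over maps $f$ holomorphic near the closed disc with $f(0)=a$.
* **(H)** ([H, Theorem 4.3.4].) A plurisubharmonic function on $\mathbb C^m$ has the same supremum on $K$ and on $\widehat K$.
* **(OT)** (Ohsawa–Takegoshi [OT].) Let $\Omega$ be a bounded pseudoconvex domain and $H$ an affine complex hyperplane. Every square integrable holomorphic function $\chi$ on $\Omega\cap H$ has a holomorphic extension $F$ to $\Omega$ with $\int_\Omega|F|^2\le c\int_{\Omega\cap H}|\chi|^2$. The constant depends only on a bound for the diameter of $\Omega$.

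Let $\|\cdot\|$ denote the operator norm. Suppose $F$ is a bounded holomorphic function with values in rectangular matrices. The maximum principle applied to $\Phi^{-1}F$ gives the interpolation principle
$$FF^*\le W\text{ a.e. on }\mathbb T\quad\Longrightarrow\quad F(0)F(0)^*\le G(W).\tag{3}$$
Consequently $G(W)$ does not depend on the choice of $\Phi$, and $G$ is monotone and positively homogeneous.

For a family $\mathcal A\subset M_N$ and $k\geq 1$, let
$$K(\mathcal A,k)=\{a\in M_{N\times k}:aa^*\le A\text{ for some }A\in\mathcal A\}.$$

**Proposition 5.** For $K=K(\mathcal A,k)$ we have
$$\widehat K=\{a:aa^*\in\mathfrak I(\mathcal A)\}.$$
Suppose moreover that $0<\lambda I\le A\le\Lambda I$ for all $A\in\mathcal A$. Put
$$h(a)=\inf_W\|G(W)^{-1/2}a\|,$$
with the infimum over $\mathcal A$-valued step functions. Then $\log h$ is plurisubharmonic and $\widehat K=\{h\le1\}$. Also, $h$ is $\lambda^{-1/2}$-Lipschitz, $h(ta)=|t|h(a)$, and $h(a)\ge\Lambda^{-1/2}\|a\|$.

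*Proof.* We begin with the definite case. The last three properties follow from $\lambda I\le G(W)\le\Lambda I$. Let
$$u(a)=\min_{A\in\mathcal A}\log\|A^{-1/2}a\|,$$
and let $v$ be its envelope in (P). We claim that $v=\log h$. This is clear at $0$, so let $a\ne0$.

Given $W=\Phi\Phi^*$, put $f=\Phi\,\Phi(0)^{-1}a$. This function is bounded and bounded away from zero. It satisfies $f(0)=a$ and
$$\|W^{-1/2}f\|=\|G(W)^{-1/2}a\|\quad\text{a.e. on }\mathbb T.\tag{4}$$
Using the discs $f(t\zeta)$ and dominated convergence as $t\uparrow1$, we obtain $v(a)\le\log\|G(W)^{-1/2}a\|$. Thus $v\le\log h$.

Conversely, let $f$ be holomorphic near the closed disc with $f(0)=a$. We may assume it has no zero on $\mathbb T$. Indeed, if $f(\zeta_0)=0$ with $|\zeta_0|=1$, dividing by $1-\zeta/\zeta_0$ changes neither $f(0)$ nor $\int u\circ f$.

Given $\eta>0$, continuity and compactness provide an $\mathcal A$-valued step function $W$ such that $\log\|W^{-1/2}f\|\le u\circ f+\eta$ on $\mathbb T$. Let $g$ be holomorphic, with real part the Poisson integral of $u\circ f$. Applying (3) to $e^{-g-\eta}f$ gives
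$$\log h(a)\le\int_{\mathbb T} u\circ f+\eta.$$
This proves the claim, so $\log h$ is plurisubharmonic.

Since $h\le1$ on $K$, (H) gives $\widehat K\subset\{h\le1\}$. If $h(a)<1$, then (4) provides a bounded analytic disc with centre $a$ and almost all boundary values in $K$. Hence $a\in\widehat K$. Homogeneity and closedness now give $\widehat K=\{h\le1\}$.

For a general family, the compact sets $K^\varepsilon=K(\mathcal A+\varepsilon I,k)$ decrease to $K$. Hence $\|P\|_{K^\varepsilon}\to\|P\|_K$ for every polynomial $P$, and $\widehat K=\bigcap_\varepsilon\widehat{K^\varepsilon}$.

If $a\in\widehat K$, the definite case gives step functions $W_j$ with $aa^*\le(1+1/j)\,G(W_j+I/j)$. Passing to a convergent subsequence shows that $aa^*\in\mathfrak I(\mathcal A)$.

Conversely, suppose $aa^*\le M=\lim M_j$, where $M_j=G(W_j+\varepsilon_jI)$. Write $a=M^{1/2}b$ with $\|b\|\le1$. The points $M_j^{1/2}b\in\widehat{K^{\varepsilon_j}}$ converge to $a$. So $a\in\widehat{K^\varepsilon}$ for every $\varepsilon>0$. ∎

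## 3. Proof of Theorem 3

If $W=\Phi\Phi^*$ and $T\ge0$, subharmonicity of $\|T^{1/2}\Phi^{\otimes n}\|_2^2$ gives
$$\operatorname{Tr}G(W)^{\otimes n}T\le\int_{\mathbb T}\operatorname{Tr}W^{\otimes n}T.$$
Taking limits, and using monotonicity of tensor powers on positive matrices, we get $\mathfrak I(\mathcal A)\subset\mathcal C(\mathcal A)$.

Conversely, let $C\in\mathcal C(\mathcal A)\subset M_N$ and $K=K(\mathcal A,N)$. By Proposition 5, it suffices to prove that $C^{1/2}\in\widehat K$.

Let $P$ be a homogeneous polynomial of degree $n$ on $M_N$. Decompose $a\mapsto a^{\otimes n}$ into blocks $\pi(a)$ that are irreducible under $U(N)$. Using one block from each equivalence class, write $P(a)=\sum_\pi\operatorname{Tr}X_\pi\pi(a)$. Schur orthogonality gives
$$\int_{U(N)}|P(aU)|^2\,dU=\sum_\pi\frac{\operatorname{Tr}X_\pi^*X_\pi\,\pi(aa^*)}{\dim\pi}=\operatorname{Tr}(aa^*)^{\otimes n}T,$$
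for some $T\ge0$ independent of $a$. Since $A^{1/2}U\in K$ for $A\in\mathcal A$, it follows that
$$\int_{U(N)}|P(C^{1/2}U)|^2\,dU\le\max_{A\in\mathcal A}\int_{U(N)}|P(A^{1/2}U)|^2\,dU\le\|P\|_K^2.$$

The homogeneous polynomials of degree $n$ restrict to a translation invariant subspace of $L^2(U(N))$. On the diagonal, its reproducing kernel is constant and equal to its dimension, which is at most $(n+1)^{N^2}$. Therefore
$$|P(C^{1/2})|\le(n+1)^{N^2/2}\|P\|_K.$$

The set $K$ is invariant under multiplication by unimodular scalars. So each homogeneous part of an arbitrary polynomial $P$ has norm at most $\|P\|_K$ on $K$, and
$$|P(C^{1/2})|\le(\deg P+1)^{1+N^2/2}\|P\|_K.$$
Apply this to $P^m$, take $m$-th roots and let $m\to\infty$. We obtain $C^{1/2}\in\widehat K$. ∎

## 4. Testing as polynomial approximation

From now on $N=d^2=\dim V$. Put
$$\ell(Z)=\operatorname{Tr}Z,\qquad H=\{Z\in V:\ell(Z)=1\},$$
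$$K_1=\{\rho^{1/2}Y:\rho\in\mathcal R,\ \|Y\|_2\le1\},\qquad K_0=\{Y\sigma^{1/2}:\sigma\in\mathcal S,\ \|Y\|_2\le1\}.$$
Then $K:=K_0\cup K_1$ equals $K(\mathcal L,1)$. Multiplying both families by $t>0$ multiplies $Q$ by $t$, $p_n$ by $t^n$, and $K_0,K_1$ by $\sqrt t$.

Say that $X$ *joins* $A$ to $B$ if some connected subset of $X$ meets both. This property passes to the intersections of decreasing sequences of compact sets $X_j,A_j,B_j$, by taking a Hausdorff limit of compact connected sets. In particular, the supremum defining $Q$ is attained.

**Lemma 6.** $Q\ge1$ if and only if $\widehat K\cap H$ joins $K_0$ to $K_1$.

*Proof.* Suppose $\tau\ge1$ on an admissible set $\Gamma$. For $M\in\Gamma$, put $Z_M=M(I)/\tau(M)\in H$. By Cauchy–Schwarz, $|Z_M\rangle\langle Z_M|\le M$. Thus $Z_M\in\widehat K$ by Proposition 5. Also $Z_M\in K_1$ when $M=L_\rho$, and $Z_M\in K_0$ when $M=R_\sigma$. The continuous image of $\Gamma$ is the required connected set.

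Conversely, let $\Sigma\subset\widehat K\cap H$ be connected and contain $Z_0\in K_0$ and $Z_1\in K_1$. The operators $|Z\rangle\langle Z|$, $Z\in\Sigma$, form a connected subset of $\mathfrak I(\mathcal L)$ on which $\tau=1$. Choose $\sigma,\rho$ with $|Z_0\rangle\langle Z_0|\le R_\sigma$ and $|Z_1\rangle\langle Z_1|\le L_\rho$. Attach the segments from these two rank one operators to $R_\sigma$ and $L_\rho$, respectively. The resulting set is admissible, and $\tau\ge1$ on it. ∎

Define
$$e_n=\min_P\ \max_{j=0,1}\|P-j\ell^n\|_{K_j},$$
where $P$ ranges over the homogeneous polynomials of degree $n$ on $V$. Let $m_n=\dim\operatorname{Sym}^nV\le(n+1)^{N-1}$. By Schur's lemma, the orthogonal projection onto $\operatorname{Sym}^nV$ is
$$m_n\int_{\|Y\|_2=1}|Y^{\otimes n}\rangle\langle Y^{\otimes n}|\,dY.\tag{5}$$

We need one inequality of Cheng and Liu [CL, Theorem 3.1], which sharpens a bound of Li [Li]. If $A,B\ge0$ have orthonormal eigenbases $(x_i),(y_j)$ with eigenvalues $(a_i),(b_j)$, then
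$$\min_{0\le T\le I}\big[\operatorname{Tr}A(I-T)+\operatorname{Tr}BT\big]\le4\sum_{i,j}\min(a_i,b_j)\,|\langle y_j,x_i\rangle|^2.\tag{6}$$
Their proof is short. List all the eigenvectors as $w_1,w_2,\dots$ in order of decreasing eigenvalue. Measure their projections successively, and decide by the first success. By Gao's union bound [G], on input $w_k$ the first success occurs at step $k$ except with probability at most $4\sum_{l<k}|\langle w_l,w_k\rangle|^2$. Summing against the eigenvalues gives (6).

**Lemma 7.** $e_n^2\le p_n\le16\,m_ne_n^2$.

*Proof.* For $P(Z)=\operatorname{Tr}XZ^{\otimes n}$ we have
$$\begin{aligned}
P(Y\sigma^{1/2})&=\operatorname{Tr}\big[(\sigma^{1/2})^{\otimes n}X\,Y^{\otimes n}\big],\\
(\ell^n-P)(\rho^{1/2}Y)&=\operatorname{Tr}\big[(I-X)(\rho^{1/2})^{\otimes n}\,Y^{\otimes n}\big].
\end{aligned}\tag{7}$$
Take $X$ to be an optimal test. Since $X^2\le X$ and $(I-X)^2\le I-X$, Cauchy–Schwarz gives $e_n^2\le p_n$.

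Conversely, represent an optimal polynomial by a permutation invariant matrix $X$, not necessarily Hermitian. By (5) and (7),
$$\operatorname{Tr}X^*BX\le m_ne_n^2,\qquad\operatorname{Tr}(I-X)A(I-X)^*\le m_ne_n^2$$
for $A=\rho^{\otimes n}$ and $B=\sigma^{\otimes n}$. By linearity, the same holds for all $A\in\operatorname{conv}\{\rho^{\otimes n}\}$ and $B\in\operatorname{conv}\{\sigma^{\otimes n}\}$. In eigenbases of such $A$ and $B$,
$$\begin{aligned}
2m_ne_n^2&\ge\sum_{i,j}\Big(a_i|\langle y_j,(I-X)x_i\rangle|^2+b_j|\langle y_j,Xx_i\rangle|^2\Big)\\
&\ge\frac12\sum_{i,j}\min(a_i,b_j)\,|\langle y_j,x_i\rangle|^2.
\end{aligned}$$
The minimax theorem and (6) now give
$$p_n\le\max_{A,B}\min_T\big[\operatorname{Tr}A(I-T)+\operatorname{Tr}BT\big]\le16\,m_ne_n^2.\qquad∎$$

## 5. Proof of Theorem 1

First let both families be definite, with extreme eigenvalues $\lambda$ and $\Lambda=\kappa\lambda$. Then $d\lambda\le Q\le d\Lambda$. For the lower bound, join $L_\rho$ and $R_\sigma$ to $\lambda\,\mathrm{id}_V$ by segments. For the upper bound, use $\tau(L_\rho)=\operatorname{Tr}\rho$.

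Rescale so that $Q=1$. Then $(d\kappa)^{-1}\le\lambda\le\Lambda\le\kappa/d$. In §§5.1–5.2, $c$ denotes constants depending only on $d$ and $\kappa$, and $h$ is the function of Proposition 5 for $K$.

### 5.1. The upper bound in (2)

The argument is modelled on the proof of the Bernstein–Walsh–Siciak approximation theorem by holomorphic extension.

The set $\Omega=\{h<1\}$ is a star-shaped pseudoconvex domain contained in the ball of radius $\sqrt\Lambda$. It contains the sets $U_j=\bigcup_{0<\theta<1}\theta K_j$.

No component of $\Omega\cap H$ meets both $U_0$ and $U_1$. Otherwise there would be a path between them in $\Omega\cap H$. By compactness of the path, $\theta\widehat K\cap H$ would join $\theta K_0$ to $\theta K_1$ for some $\theta<1$. Lemma 6 would then give $\theta^2Q\ge1$, a contradiction.

Let $\chi$ equal $1$ on the components of $\Omega\cap H$ that meet $U_1$, and $0$ on the others. This locally constant function is holomorphic. By (OT), there is a holomorphic function $F$ on $\Omega$ with
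$$F=j\ \text{ on }U_j\cap H\quad(j=0,1),\qquad\int_\Omega|F|^2\le c.$$
If $\Omega\cap H$ is empty, take $F=0$. Write $F=\sum_kF_k$ for the homogeneous expansion at $0$, and set
$$P_n=\sum_{k=0}^nF_k\,\ell^{n-k}.$$

Fix $Z\in K_j$. The function
$$g(\zeta)=\frac{F(\zeta Z)-j}{1-\zeta\ell(Z)}$$
is holomorphic in the unit disc, because $\zeta Z\in U_j\cap H$ at any zero of the denominator there. Its $n$-th Taylor coefficient is $P_n(Z)-j\ell(Z)^n$.

Put $\delta=1/(6n)$. If $|\zeta|\le1-\delta$, the open ball of radius $\delta\sqrt\lambda$ about $\zeta Z$ lies in $\Omega$, by the Lipschitz bound on $h$. The mean value inequality gives $|F(\zeta Z)|\le cn^N$.

At least one radius $t\in\{1-\delta,1-3\delta\}$ satisfies $\big|1-t|\ell(Z)|\big|\ge\delta/2$. This is clear if $|\ell(Z)|\le1/2$. Otherwise, the two values of $t|\ell(Z)|$ differ by at least $\delta$.

On the circle of this radius, $|g|\le cn^{N+1}$. Since $t^{-n}\le2$, Cauchy's estimate gives $e_n\le cn^{N+1}$. By Lemma 7,
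$$p_n\le cn^{3N+1}\le cn^{4N}.$$

### 5.2. The lower bound in (2)

Let $P$ attain $e_n$, and let $Y\in V$ satisfy $\ell(Y)=0$ and $\|Y\|_2=1$. The key point is that
$$\partial_YP=\partial_Y(P-j\ell^n)\quad\text{for both }j=0\text{ and }j=1.$$
If $Z\in K_j$ and $|\zeta|\le\sqrt\lambda/n$, then $Z+\zeta Y\in(1+1/n)K_j$. On this set $|P-j\ell^n|\le3e_n$. Cauchy's estimate therefore gives $|\partial_YP|\le cne_n$ on all of $K$, and hence on $\widehat K$. By homogeneity,
$$|\partial_YP(Z)|\le cne_n\,h(Z)^{n-1}\qquad(Z\in H).\tag{8}$$

By Lemma 6, some connected set $\Sigma\subset\widehat K\cap H$ contains points $Z_0\in K_0$ and $Z_1\in K_1$. Since $H$ has real dimension $2N-2$, we can cover $\Sigma$ by at most $cn^{2N-2}$ open balls of radius $1/n$ centred in $\Sigma$. Connectedness gives a chain of distinct, successively intersecting balls leading from $Z_0$ to $Z_1$.

The polygon from $Z_0$ to $Z_1$ through their centres lies in $H$ and has length at most $cn^{2N-3}$. On it, $h\le1+c/n$. Integrating (8) along the polygon gives
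$$1-2e_n\le|P(Z_1)-P(Z_0)|\le cn^{2N-2}e_n.$$
Thus $p_n\ge e_n^2\ge c^{-1}n^{-4N}$. This proves (2).

### 5.3. Arbitrary families

*Upper bound.* Suppose $Q(\mathcal R,\mathcal S)<1$. As $\varepsilon\downarrow0$, the sets $K_0,K_1,\widehat K$ associated with $(\mathcal R+\varepsilon I,\mathcal S+\varepsilon I)$ decrease to those associated with $(\mathcal R,\mathcal S)$. Joining passes to decreasing intersections, so Lemma 6 gives $Q(\mathcal R+\varepsilon I,\mathcal S+\varepsilon I)<1$ for some $\varepsilon>0$.

Since $p_n(\mathcal R,\mathcal S)\le p_n(\mathcal R+\varepsilon I,\mathcal S+\varepsilon I)$, (2) gives $\limsup p_n^{1/n}<1$. By scaling, $\limsup p_n^{1/n}\le Q$ for all families.

*Lower bound.* By scaling and Lemma 7, it suffices to show that $\sum_ne_n<\infty$ implies $Q<1$.

Call a formal power series on $V$ *summable on* a compact set $X$ if the supremum norms on $X$ of its homogeneous parts have a finite sum. Such series form an algebra, and summation is a homomorphism into $C(X)$. A series summable on $K$ is summable on $\widehat K$.

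Let $P_n$ attain $e_n$, and define the formal series
$$S_0=\sum_{n\ge1}P_n,\qquad S_1=S_0-\sum_{n\ge0}\ell^n.$$
If $\sum e_n<\infty$, then $S_j$ is summable on $K_j$. Hence
$$F:=(1-\ell)S_0=1+(1-\ell)S_1$$
is summable on both $K_0$ and $K_1$, and $F=j$ on $K_j\cap H$. It follows that
$$B:=S_0(F-1)=FS_1$$
is also summable on both sets. Thus $F$ and $B$ define continuous functions on $\widehat K$, and they satisfy
$$F^2-F=(1-\ell)B.$$
So $F$ takes only the values $0$ and $1$ on $\widehat K\cap H$. This set therefore cannot join $K_0$ to $K_1$, and Lemma 6 gives $Q<1$. ∎

## 6. Proof of Theorem 2

**Chernoff and direct exponents.** The first formula is Theorem 1. Next, $r<E_{\rm dir}(s)$ holds exactly when some sequence of tests has $\operatorname{rate}\alpha_n>r$ and $\operatorname{rate}\beta_n>s$. This is equivalent to $\limsup p_n(e^r\mathcal R,e^s\mathcal S)^{1/n}<1$, and Theorem 1 gives the second formula.

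**Stein exponent.** If $Q(\mathcal R,e^s\mathcal S)<1$, Theorem 1 gives $s\le E_{\rm St}$. Conversely, let $s<E_{\rm St}$. We must make both $\alpha_n$ and $e^{ns}\beta_n$ exponentially small. If $s<0$, take $T=I$.

If $s\geq0$, choose $s'<E_{\rm St}$ and $\eta\in(0,1)$ with $(1-\eta)s'>s$. Take $k$ so large that $(1-\eta)s'-k^{-1}\log2>s$ and some $k$-copy test has $\alpha_k<\eta$ and $\beta_k\le e^{-ks'}$.

Apply this test to $m=\lfloor n/k\rfloor$ disjoint blocks, and accept $\mathcal R$ if at least $(1-\eta)m$ blocks do. Hoeffding's inequality and the union bound give
$$\alpha_n\le e^{-2m(\eta-\alpha_k)^2},\qquad\beta_n\le2^me^{-(1-\eta)mks'},$$
as required.

**Strong converse exponent.** Denote the claimed value by $\varphi(s)$. The maximum exists by compactness, and it is nonnegative. Theorem 3 and the definition of $\mathcal C$ imply
$$\varphi(s)\le\varphi(s')\le\varphi(s)+s'-s\qquad(s'\ge s).\tag{9}$$

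Let $\rho$ attain $\varphi(s)$. By Theorem 3, every test satisfies
$$e^{n\varphi(s)}(1-\alpha_n(T))\le e^{n\varphi(s)}\operatorname{Tr}\rho^{\otimes n}T\le\max\{1,e^{ns}\beta_n(T)\}.$$
Hence $E_{\rm sc}(s)\ge\varphi(s)$.

Now let $r>\varphi(s)$. By (9), there is $s'>s$ with $r>\varphi(s')$. For each $\rho\in\mathcal R$, Theorem 3 provides $k$ and $X\ge0$ such that
$$\operatorname{Tr}\rho^{\otimes k}X>e^{-kr},\qquad\operatorname{Tr}A^{\otimes k}X\le1\quad(A\in\mathcal D\cup e^{s'}\mathcal S).$$
The first condition is open in $\rho$. So finitely many pairs $(k_i,X_i)$, $1\le i\le q$, suffice for all of $\mathcal R$.

Let $B_n$ be the average, over $i$ and over all permutations of the $n$ factors, of $X_i^{\otimes\lfloor n/k_i\rfloor}\otimes I$. For $\omega\in\mathcal D$, $\sigma\in\mathcal S$ and $\rho\in\mathcal R$,
$$\operatorname{Tr}\omega^{\otimes n}B_n\le1,\qquad\operatorname{Tr}\sigma^{\otimes n}B_n\le c\,e^{-ns'},\qquad\operatorname{Tr}\rho^{\otimes n}B_n\ge e^{-nr}/q,$$
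with $c$ independent of $n$ and $\sigma$.

We bound $\|B_n\|$ by the postselection argument of [CKR]. The top spectral projection of $B_n$ belongs to $\operatorname{Sym}^nV$. It is an eigenvector, with eigenvalue $\|B_n\|$, of the positive operator of left multiplication by $B_n$. Taking the trace of that operator against (5) gives
$$\|B_n\|\le m_n\int_{\|Y\|_2=1}\operatorname{Tr}(YY^*)^{\otimes n}B_n\,dY\le m_n.$$
Thus $T_n=B_n/m_n$ is a test. Since $m_n$ grows polynomially, these tests show that $E_{\rm sc}(s)\le r$. ∎

## 7. Proof of Theorem 4

Put $\rho=\psi\psi^*$. For Hermitian $X\in M_2$,
$$\langle\psi,X\psi\rangle=\tfrac12\operatorname{Tr}X-\operatorname{Im}X_{12}.\tag{10}$$

*The bounds (1).* Every element of $\mathcal C(\mathcal R)$ lies below $\rho$. By Theorem 3, or by [FMVW], $\mathcal C(\mathcal S)$ consists of the positive matrices lying below some $\sigma_t=\sigma_0\#_t\sigma_1$. Each $\sigma_t$ is real with determinant $\Delta$, so (10) gives $D(\rho\|\sigma_t)=s_0$.

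As $\alpha\uparrow1$, $D_\alpha(\rho\|\sigma_t)\to s_0$ uniformly in $t$. For $\alpha>1$ we have $D_\alpha^*(\rho\|\sigma_t)\ge s_0$. The divergence $D_\alpha$, $0<\alpha<1$, is order reversing in both arguments, and $D$ and $D^*_\alpha$ are order reversing in the second. Hence $\min_CD(\rho\|C)=s_0$. Moreover, for every $s<s_0$, the first bound in (1) is positive and the second is zero.

*A nonreal mean of real matrices.* The matrices $A_j=e^{s_0}\sigma_j$ are real, do not commute, and have determinant one. Let $W=\Phi\Phi^*$ take the values $I,A_0,A_1$ on three arcs, and put $M(\zeta)=\Phi(\zeta)\Phi(\zeta)^*$ for $|\zeta|<1$.

Composing with an automorphism of the disc shows that each $M(\zeta)$ is an interpolation mean of $I,A_0,A_1$. The maximum principle for $(\det\Phi)^{\pm1}$ gives $\det M(\zeta)=1$. We claim that some $M(\zeta)$ is not real.

Suppose they are all real. After multiplying $\Phi$ on the right by a constant unitary, we may assume that $\Phi(0)=B:=M(0)^{1/2}$. Put $\Psi=B^{-1}\Phi$. Then $\Psi(0)=I$, and $\Psi(\zeta)\Psi(\zeta)^*$ equals its transpose.

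The function $\Psi(\zeta)\Psi(w)^*$ is holomorphic in $(\zeta,\bar w)$, so it is symmetric for all $\zeta,w$. Taking $w=0$ shows that each $\Psi(\zeta)$ is symmetric. Two symmetric matrices with a symmetric product commute. Hence $\Psi(\zeta)$ commutes with $\Psi(w)^*$ for all $\zeta,w$, and the $\Psi(\zeta)$ form a commuting set of normal matrices.

The boundary values of $\Psi\Psi^*$, namely $B^{-2}$, $B^{-1}A_0B^{-1}$ and $B^{-1}A_1B^{-1}$, therefore commute. Then $B$ commutes with all three, and $A_0A_1=A_1A_0$. This contradiction proves the claim.

*Conclusion.* The set $\mathcal C(\{I,A_0,A_1\})$ thus contains a nonreal matrix $M$ of determinant one. It also contains $\overline M$, since it is invariant under entrywise conjugation. The matrix $\log M$ is traceless and nonreal. By (10), we may assume that $\langle\psi,(\log M)\psi\rangle>0$.

For small $t>0$ we then have $\langle\psi,M^{-t}\psi\rangle=e^{-\eta}$ with $\eta>0$. Consequently
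$$e^\eta\rho\le M^t=I\#_tM\in\mathcal C(\{I,M\})\subset\mathcal C(\{I,A_0,A_1\}).$$
The sets $K(\{I,A_0,A_1\},1)$ and $K(\mathcal D\cup\{A_0,A_1\},1)$ coincide, since $I$ and $\mathcal D$ each contribute the unit ball. Applying Theorem 3 and Proposition 5 to the vector $e^{\eta/2}\psi$ gives
$$e^\eta\rho\in\mathfrak I(\mathcal D\cup e^{s_0}\mathcal S).$$

By Theorem 2 and (9), $E_{\rm sc}(s)>0$ for $s_0-\eta<s<s_0$. For such $s$, the condition $\operatorname{rate}\beta_n>s$ forces $\alpha_n\to1$. Hence $E_{\rm dir}(s)=0$ and $E_{\rm St}\le s_0-\eta$. Both inequalities in (1) are therefore strict. ∎
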